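\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\def\RR{\mathbb{R}}
\def\pa{\partial}
\def\na{\nabla}
\def\vphi{\varphi}
\def\eps{\varepsilon}
\def\ee{\mathrm{e}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Planar Hele-Shaw tumors have finitely many singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hele-Shaw model of tumor growth in the plane, with a growth rate that decreases linearly with the pressure. We prove that every tumor which starts from a smooth patch is bounded by analytic curves at all but finitely many times. The same holds, away from the initial time, for the classical Hele-Shaw flow, whose singular times were known to be countable.

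Both results follow from a local theorem for the planar obstacle problem: every small, strictly one-sided perturbation removes a singularity. The main difficulty is that two fronts can touch to arbitrarily high order. We deal with it through a frequency formula adapted to a curve, and an iteration which either detects a finite order of contact or converges to an analytic curve along which the fronts coincide.
\end{abstract}

\maketitle

\section{Introduction}

We study the tumor growth model
\begin{equation}\label{eq:model}
\pa_t n=\Delta p+nG(p),\qquad 0\le n\le 1,\quad p\ge0,\quad p(1-n)=0\qquad\text{in }\RR^2\times(0,\infty),
\end{equation}
where $n$ is the density of tumor cells, $p$ is the pressure, and growth follows the logistic law
\begin{equation}\label{eq:G}
G(p)=g-\beta p,\qquad g,\beta>0.
\end{equation}
The initial density $n^0\not\equiv0$ is a compactly supported $BV$ function with values in $[0,1]$. Perthame, Quir\'os and V\'azquez \cite{PQV} constructed the solution as an incompressible limit of porous medium equations, and proved its uniqueness.

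Mellet, Perthame and Quir\'os \cite[Theorem 4.1]{MPQ} showed that a weighted time integral of the pressure solves an obstacle problem. For the law \eqref{eq:G}, their result says that
\begin{equation}\label{eq:baiocchi}
u(t)=\int_0^t \ee^{g(t-s)}p(s)\,ds
\end{equation}
is the compactly supported solution of
\begin{equation}\label{eq:global}
u\ge0,\qquad \Delta u\le 1-\ee^{gt}n^0+\beta u,\qquad\text{with equality in }\Omega(t):=\{u(t)>0\}.
\end{equation}
The open set $\Omega(t)$ is the tumor: almost everywhere, $n(t)=1$ in $\Omega(t)$ and $n(t)=\ee^{gt}n^0$ outside. Away from $\supp n^0$, problem \eqref{eq:global} becomes
\begin{equation}\label{eq:obstacle}
u\ge0,\qquad \Delta u=\chi_{\{u>0\}}+\beta u.
\end{equation}
A free boundary point of \eqref{eq:obstacle} is \emph{regular} if, near it, the free boundary is an analytic arc with $u>0$ on exactly one side. Otherwise it is \emph{singular}. We call $t$ a \emph{singular time} if $u(t)$ has a singular point.

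\medskip

\noindent\textit{Some notations. } We identify $\RR^2$ with $\mathbb C$ and write $z=x+iy=r\ee^{i\theta}$, so that $z\cdot\na=r\pa_r$. The \emph{axis} is the line $\{y=0\}$, and \emph{even} and \emph{odd} refer to the variable $y$. We set
$$
\langle f_1,f_2\rangle_r=\frac1\pi\int_0^{2\pi}(f_1f_2)(r\ee^{i\theta})\,d\theta,\qquad \|f\|_r^2=\langle f,f\rangle_r .
$$

\medskip

It is proved in \cite{MPQ} that the tumor boundary is smooth wherever the healthy region is thick enough, and everywhere for large times. Before then, fronts may collide, holes may close and cusps may form. Our main result, proved in Section~\ref{sect:times}, is that this happens only finitely many times. Let
$$
t_*=\inf\{t>0:\ \supp n^0\subset\Omega(t)\}.
$$

\begin{theorem}[Finitely many singular times]\label{thm:tumor}
Let $(n,p)$ be the solution of \eqref{eq:model}--\eqref{eq:G}. Then $t_*<\infty$, and:
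\begin{itemize}
\item[(i)] for every $t_1>t_*$ there are only finitely many singular times in $[t_1,\infty)$;
\item[(ii)] if $n^0=\chi_{\Omega_0}$, with $\Omega_0$ a bounded open set of class $C^2$, then $t_*=0$ and there are only finitely many singular times in $(0,\infty)$;
\item[(iii)] at a singular time $t>t_*$, the singular set consists of finitely many points and finitely many analytic Jordan curves. At any other time $t>t_*$, $\pa\Omega(t)$ is a finite union of disjoint analytic Jordan curves, which depend continuously on $t$ in the $C^1$ topology.
\end{itemize}
\end{theorem}

The conclusion is also new for the classical Hele-Shaw flow. Given a nonempty bounded Lipschitz open set $O\subset\RR^2$, this flow is described by the compactly supported solutions of
\begin{equation}\label{eq:HS}
u(t)\ge0,\qquad \Delta u(t)=\chi_{\{u(t)>0\}}\ \text{ in }\RR^2\setminus\overline O,\qquad u(t)=t\ \text{ in }\overline O.
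\end{equation}

\begin{theorem}[The classical Hele-Shaw flow]\label{thm:HS}
For every $t_1>0$, the flow \eqref{eq:HS} has only finitely many singular times in $[t_1,\infty)$.
\end{theorem}

The study of how rare singularities are in monotone families of obstacle problems began with Monneau's proof of Schaeffer's conjecture in the plane \cite{Mo}. Figalli, Ros-Oton and Serra \cite{FRS} proved regularity for almost every value of the parameter up to dimension four; see \cite{Ki,Hu} for dimensions five and six. For the planar flow \eqref{eq:HS}, it is shown in \cite{FRS} that the singular times have Hausdorff dimension at most $1/4$, and Franceschini and Zato\'n \cite{FZ} proved that they are countable. These results do not prevent singular times from accumulating. For tumors driven by a nutrient, the regularity of the hitting time and the space-time geometry of the singularities are studied in \cite{CJK,CKM}.

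Theorems \ref{thm:tumor} and \ref{thm:HS} rest on a local result in which time does not appear. It is proved in Section~\ref{sect:one.sided}.

\begin{theorem}[One-sided perturbations remove singularities]\label{thm:local}
Let $\beta\ge0$, and let $u$ solve \eqref{eq:obstacle} in a disc $B$ whose center $X_0$ is a singular point.
\begin{itemize}
\item[(i)] There are $\eps,\rho>0$ with the following property. Let $\tilde u$ solve \eqref{eq:obstacle} in $B$, with $|\tilde u-u|\le\eps$. Assume that $\tilde u-u$ does not change sign in $B$ and vanishes at no point of $\{u>0\}$. Then $\tilde u$ has no singular point in $B_\rho(X_0)$.
\item[(ii)] Either $X_0$ is an isolated singular point of $u$, or $\{u=0\}$ coincides near $X_0$ with an analytic arc through $X_0$.
\end{itemize}
\end{theorem}

Part (i) is an analogue of the theorem of Hardt and Simon \cite{HS} on minimizing hypersurfaces lying on one side of an isolated singularity. Explicit flows in which a cusp appears and disappears at once were found by Howison \cite{Ho}, and Sakai \cite{Sa3} studied the flow issuing from a corner or a cusp. For $\beta=0$, part (ii) is due to Sakai \cite{Sa1,Sa2}. His proof uses that $\bar z-4\pa_zu$ is holomorphic in $\{u>0\}$, which is false when $\beta>0$.

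The hard case of Theorem \ref{thm:local} is that of a point where $u$ is asymptotic to $y^2/2$. Figalli and Serra \cite{FS} discovered that Almgren's frequency is monotone for the difference between $u$ and its blow-up, and that this difference is governed by the thin obstacle problem. Higher orders were reached in \cite{FRS,FZ} with curved polynomial approximations and truncated frequencies. We subtract instead the \emph{exact} solution vanishing on an analytic curve, and flatten the curve conformally. This gives a monotonicity formula with no truncation and no loss at high orders (Section~\ref{sect:models}). We then correct the curve one Taylor coefficient at a time (Section~\ref{sect:curve}). If this process never stops, the absence of loss allows us to prove that it converges. If it stops, a one-sided perturbation of $u$ blows up to a solution of the thin obstacle problem lying on one side of a homogeneous one. As in \cite{HS}, the derivative of such a solution with respect to dilations has a sign, and this excludes singular points (Section~\ref{sect:thin}).

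\medskip

\noindent\emph{Remarks. } (a) Singular times do occur, with both kinds of singular set. An annular tumor closes its hole at a point, and the gap between a disc and a concentric annulus closes along a circle.

\noindent (b) The proof uses both the dimension and the law \eqref{eq:G}. For a nonlinear $G$, the obstacle problem of \cite{MPQ} contains a memory term which need not be analytic. We do not know whether Theorem~\ref{thm:tumor} holds in that case, or in dimension three.

\section{The obstacle problem near a curve}\label{sect:models}

In this section we construct the solutions of \eqref{eq:obstacle} that vanish on an analytic curve, and we prove a monotonicity formula for the distance from $u$ to one of them.

\subsection{Known facts}

Equation \eqref{eq:obstacle} is an obstacle problem whose right-hand side, $1+\beta u$, is positive and locally Lipschitz. We will use the following classical results; see \cite{C77,C98,Bl,Mo,PSU}, and \cite{KN} for analyticity. The constants depend only on bounds for $\beta$ and $u$ and on the distance to the boundary of the domain. We denote by $\mathcal P$ the set of nonnegative quadratic forms $P$ with $\Delta P=1$.

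\begin{itemize}
\item[(O1)] Solutions satisfy interior $C^{1,1}$ estimates.
\item[(O2)] At a free boundary point $X_0$, the functions $r^{-2}u(X_0+r\,\cdot)$ converge in $C^1_{\rm loc}$ as $r\to0$. Either the limit is a rotation of $y_+^2/2$ and $X_0$ is regular, or the limit belongs to $\mathcal P$ and $X_0$ is singular.
\item[(O3)] Let $u_j\to u$ locally uniformly be solutions, with coefficients $\beta_j\to\beta$. Limits of free boundary points of $u_j$ are free boundary points of $u$. Near a regular point of $u$, the free boundaries of $u_j$ are eventually regular graphs, which converge in $C^1$. In particular, limits of singular points are singular.
\item[(O4)] (Monneau's formula.) If $0$ is a singular point and $P\in\mathcal P$, then
$$
\|\rho^{-2}u(\rho\,\cdot)-P\|_1^2\le\|r^{-2}u(r\,\cdot)-P\|_1^2+Cr\qquad\text{for }0<\rho<r.
$$
\end{itemize}

The function $\rho^{-2}u(\rho\,\cdot)$ solves \eqref{eq:obstacle} with coefficient $\rho^2\beta$. Hence, until the end of Section~\ref{sect:one.sided}, we may and do assume that $u$ is defined in $B_2$ and that $\beta\le\eta$, where $\eta\le1/10$ is the absolute constant of Lemma~\ref{lem:model}.

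\subsection{The model solutions}

For $0<R\le1$, let $\mathcal A_R$ be the Banach algebra of power series $f=\sum f_{ab}z^a\bar z^b$ with norm
$$
[f]_R=\sum_{a,b\ge0}(1+a+b)|f_{ab}|R^{a+b}.
$$
A holomorphic map $\vphi$ on $B_R$ is called \emph{$R$-admissible} if $[\vphi'-1]_R\le\eta$. Such a map is injective, and is $r$-admissible for all $r<R$. We write $\omega=|\vphi'|^2$.

\begin{lemma}\label{lem:model}
If $\eta$ is small enough and $\vphi$ is $R$-admissible, then the Cauchy problem
$$
\Delta U=\omega(1+\beta U)\quad\text{in }B_R,\qquad U=|\na U|=0\quad\text{on the axis}
$$
has a unique real analytic solution. It has the form $U=\frac12y^2\Theta$, where $[\Theta-1]_R\le1/10$ and $\Theta\in\mathcal A_R$ depends smoothly on $\vphi'\in\mathcal A_R$. In $B_R$ we have
\begin{equation}\label{eq:U}
U\ge\frac{y^2}3,\qquad z\cdot\na U\le\Big(2+\frac{|z|}{2R}\Big)U,\qquad \frac12\le\omega\le2,\qquad 2\omega+z\cdot\na\omega\ge0.
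\end{equation}
For $k\ge1$, the analytic solution of $\Delta L=\beta\omega L$ with the same Cauchy data on the axis as $\im z^k$ satisfies, with an absolute constant $C$,
\begin{equation}\label{eq:L}
|L(z)-\im z^k|\le C|z|^{k+2}/k\qquad\text{in }B_R.
\end{equation}
\end{lemma}

\begin{proof}
An analytic solution is determined by its Cauchy data, which gives uniqueness and shows that $U$ and $L$ are real. For existence we treat $z$ and $\bar z$ as independent variables, in the classical way \cite{Ve}. For $a,b\ge1$, let
$$
\mathcal I[z^{a-1}\bar z^{b-1}]=\frac14\Big(\frac{z^a\bar z^b}{ab}-\frac{z^{a+b}}{b(a+b)}-\frac{\bar z^{a+b}}{a(a+b)}\Big),
$$
and extend $\mathcal I$ linearly. Then $\Delta\mathcal If=f$, and $\mathcal If$ has zero Cauchy data on the axis. Since $ab\ge a+b-1$,
\begin{equation}\label{eq:I}
[\mathcal If]_R\le\frac{3R^2}{2(m+1)}[f]_R\qquad\text{if all terms of $f$ have degree at least }m.
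\end{equation}
We also have $\mathcal If=\frac14\int_{\bar z}^z\int_s^{\bar z}f(s,\sigma)\,d\sigma\,ds=y^2\mathcal Jf$, where
$$
\mathcal Jf=\int_0^1\!\!\int_0^\alpha f\big(\alpha z+(1-\alpha)\bar z,\ \alpha'z+(1-\alpha')\bar z\big)\,d\alpha'\,d\alpha .
$$
Note that $\mathcal J1=1/2$ and $[\mathcal Jf]_R\le[f]_R/2$.

As $[\omega-1]_R\le3\eta$ and $\beta\le\eta$, the equation $U=\mathcal I[\omega+\beta\omega U]$ is solved in $\mathcal A_R$ by a Neumann series. The function $\Theta=2\mathcal J[\omega+\beta\omega U]$ satisfies $[\Theta-1]_R\le C\eta$. Now \eqref{eq:U} follows, because $|z\cdot\na f|\le(|z|/R)[f-1]_R$ for every $f\in\mathcal A_R$.

In the same way $L=\im z^k+\mathcal I[\beta\omega L]$. All terms of $L$ have degree at least $k$, and $[L]_r\le2(k+1)r^k$ for $r\le R$. By \eqref{eq:I}, $[L-\im z^k]_r\le Cr^{k+2}$. The weight in the norm supplies the factor $1/k$ in \eqref{eq:L}.
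\end{proof}

\subsection{The frequency}

Let $\vphi$ be $R$-admissible, and let $u$ solve \eqref{eq:obstacle} near $\vphi(\overline{B_R})$. We call
$$
v=u\circ\vphi-U
$$
the \emph{remainder} of $u$ in the chart $\vphi$. With $K=\{u\circ\vphi=0\}$, it satisfies
\begin{equation}\label{eq:v}
\Delta v=\beta\omega v-\omega\chi_K,\qquad (v,\na v)=-(U,\na U)\ \text{ on }K,\qquad v\ge0\ \text{ on the axis}.
\end{equation}
In particular $v\Delta v\ge0$. Hence $v^2$ is subharmonic and $\|v\|_r$ is nondecreasing. We set
$$
H(r)=\pi\|v\|_r^2,\qquad E(r)=\int_{B_r}\big(|\na v|^2+\beta\omega v^2\big),\qquad \kappa(r)=\int_{K\cap B_r}\omega U.
$$
When $\vphi(0)$ is a singular point, the \emph{order} of $v$ is
$$
\lambda=\sup\{\mu:\ \|v\|_r=O(r^\mu)\text{ as }r\to0\}\in[2,\infty].
$$

\begin{lemma}[Monotonicity]\label{lem:freq}
Assume that $\vphi(0)$ is a singular point of $u$.
\begin{itemize}
\item[(i)] For $0<\rho<r\le R$ we have $\|v\|_\rho\le2(\rho/r)^2\|v\|_r$.
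\item[(ii)] If $3\le k\le\lambda$, then $r^{-k}\|v\|_r$ is nondecreasing on $(0,R]$.
\item[(iii)] If $\lambda<\infty$, then $H>0$ on $(0,R]$ and $E(r)/H(r)\to\lambda$ as $r\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:v}, $rH'=2\int_{\pa B_r}v\,\pa_rv=2(E+\kappa)$. We integrate over $B_r$ the planar Rellich identity
$$
\operatorname{div}\big(|\na v|^2z-2(z\cdot\na v)\na v\big)=-2(z\cdot\na v)\Delta v .
$$
With $S=\int_0^{2\pi}(r\pa_rv)^2d\theta$, and using \eqref{eq:U}, this gives
$$
rE'=2S+\beta\int_{B_r}(2\omega+z\cdot\na\omega)v^2-2\int_{K\cap B_r}\omega\,z\cdot\na U\ge2S-\Big(4+\frac rR\Big)\kappa.
$$
Therefore the Weiss energy $W_\mu=r^{-2\mu}(E-\mu H)$ satisfies
\begin{equation}\label{eq:weiss}
r^{2\mu+1}W_\mu'\ge2\int_0^{2\pi}(r\pa_rv-\mu v)^2d\theta+\Big(2\mu-4-\frac rR\Big)\kappa.
\end{equation}

(i) Let $M=r^{-4}H$ and $\Phi=W_2+rM/(2R)$. We have $W_2'\ge-r^{-4}\kappa/R$ and $rM'=2W_2+2r^{-4}\kappa$, so that
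$$
\Phi'\ge(W_2+M/2)/R\ge\Phi/R.
$$
By (O2), $r^{-2}v(r\,\cdot)$ converges in $C^1_{\rm loc}$ to a harmonic quadratic form, and hence $\Phi(0+)=0$. Thus $\Phi\ge0$, that is,
\begin{equation}\label{eq:E2}
E\ge\Big(2-\frac r{2R}\Big)H.
\end{equation}
Since $rH'\ge2E$, the function $\ee^{r/R}M$ is nondecreasing.

(ii) Let $5/2\le\mu<\lambda$. By \eqref{eq:weiss}, $W_\mu$ is nondecreasing on $(0,R]$. Moreover $W_\mu\ge-\mu r^{-2\mu}H$, which tends to $0$ with $r$. So $W_\mu\ge0$, and $rH'\ge2\mu H$ on $(0,R]$. Now let $\mu\uparrow k$.

(iii) If $H(r)=0$, then $v=0$ in $B_r$ and $\lambda=\infty$. For every $\mu>2$, $W_\mu$ is nondecreasing near $0$. The argument in (ii), or \eqref{eq:E2} if $\lambda=2$, gives $\liminf E/H\ge\lambda$. If $\mu>\lambda$, then $W_\mu$ cannot be nonnegative near $0$, as this would imply $H=O(r^{2\mu})$. Being monotone, it is negative for all small $r$. Hence $\limsup E/H\le\mu$.
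\end{proof}

\section{The thin obstacle problem}\label{sect:thin}

This section describes the limits of rescaled remainders, and proves the rigidity property on which Theorem~\ref{thm:local} depends.

\subsection{Solutions in the plane}

We say that $V\in H^1_{\rm loc}(\RR^2)$ is a \emph{thin solution} if $V\ge0$ on the axis, $\mathfrak m=-\Delta V$ is a nonnegative measure supported on the axis, and $\langle\mathfrak m,\xi V\rangle=0$ for all test functions $\xi$. The odd part of $V$ is then harmonic in $\RR^2$, and its even part $V_e$ is again a thin solution. We recall three facts; see \cite[Chapter 9]{PSU} and \cite{FRS}.

\begin{itemize}
\item[(T1)] An even thin solution is $C^1$ in $\{y\ge0\}$, with $V\ge0$, $V_y\le0$ and $VV_y=0$ on the axis.
\item[(T2)] If $\int_{B_r}|\na V|^2=\lambda\pi\|V\|_r^2$ for all $r>0$, then $V$ is homogeneous of degree $\lambda$.
\item[(T3)] The degree of a nonzero even homogeneous thin solution is an integer, or belongs to $\{\frac32,\frac72,\frac{11}2,\dots\}$. In degree $2$, the solution is a positive multiple of $\re z^2$.
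\end{itemize}

Let $V$ be an even thin solution. The function $F=V_x-iV_y$ is holomorphic in $\{y>0\}$, and $V_xV_y=0$ on the axis by (T1). Hence $Q=F^2$ extends by reflection to an entire function, equal to $V_x^2-V_y^2$ on the axis. This device goes back to Lewy \cite{Le}.

\subsection{Solutions on one side of a homogeneous solution}

\begin{proposition}\label{prop:ordered}
Let $h\not\equiv0$ be an even thin solution, homogeneous of degree $\lambda>2$. Let $V$ be an even thin solution such that $\|V\|_r\le Cr^\lambda$ for $r\ge1$ and $V-h$ does not change sign. Assume that, for some $x_0\in\RR$,
\begin{equation}\label{eq:degenerate}
\|V(x_0+\cdot)\|_r=O(r^2)\qquad\text{as }r\to0.
\end{equation}
Then $V=h$ and $x_0=0$.
\end{proposition}

\begin{proof}
In the upper half-plane $h=\re(A_*z^\lambda)$, with $A_*\in\mathbb C\setminus\{0\}$. So $\na h$ vanishes only at the origin, and if $V=h$ then \eqref{eq:degenerate} forces $x_0=0$. We assume that $d=\pm(V-h)\ge0$ is not identically zero, and seek a contradiction.

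\emph{Step 1. Boundary conditions at infinity.} Caccioppoli's inequality gives $\int_{B_r}|Q|\le Cr^{2\lambda}$ for $r\ge1$, so $Q$ is a polynomial of degree at most $2\lambda-2$. Along a sequence $\rho\to\infty$, the functions $\rho^{-\lambda}V(\rho\,\cdot)$ therefore converge in the upper half-plane to $\re(Az^\lambda)$, for some $A\in\mathbb C$. The function $\re((A-A_*)z^\lambda)$ does not change sign there, and $\lambda>1$, so $A=A_*$. Thus the leading term of $Q$ is $(h_x-ih_y)^2$.

On the axis, $Q<0$ implies $V=0$, and $Q>0$ implies $V_y=0$. The same holds for $h$. Hence, for large $r_0$, the function $d$ satisfies a homogeneous Dirichlet or Neumann condition on each of the half-lines $\{y=0,\ \pm x>r_0\}$.

\emph{Step 2. The dilation derivative is positive.} Let
$$
Z=\lambda d-r\pa_rd=\pm(\lambda V-z\cdot\na V).
$$
In $\{r>r_0,\ 0<\theta<\pi\}$ we separate variables, $d=\sum_{m\ge0}d_m(r)e_m(\theta)$. Here $e_m$ is $\cos\alpha_m\theta$ or $\sin\alpha_m\theta$, with $\alpha_m=\alpha_0+m$ and $\alpha_0\in\{0,\frac12,1\}$. In every case $e_0>0$ and $|e_m|\le(2m+1)e_0$. The coefficients are $d_m=A_mr^{\alpha_m}+B_mr^{-\alpha_m}$, except that $d_0=A_0\log r+B_0$ when $\alpha_0=0$.

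Since $d\ge0$, we have $|d_m|\le C(m+1)d_0$, and so $A_m=0$ for $m\ge1$. Also $d_0>0$, by the strong maximum principle. Thus either $A_0>0$, or $A_0=0$ and $B_0>0$. In both cases $\lambda d_0-rd_0'\ge cr^{-\alpha_0}$ for large $r$, and consequently
$$
Z=\big(\lambda d_0-rd_0'+O(r^{-\alpha_0-1})\big)e_0>0\qquad\text{for large $r$ and }0<\theta<\pi.
$$
The even function $Z$ is continuous in $\RR^2$. It vanishes on the set $\{y=0,\ V=0\}$ and is harmonic outside it. By the maximum principle, $Z>0$ in $\{y>0\}$. Hopf's lemma then yields
\begin{equation}\label{eq:hopf}
Z(x_0+iy)\ge cy\qquad\text{for small }y>0.
\end{equation}

\emph{Step 3. The contradiction.} By \eqref{eq:degenerate}, $V(x_0)=0$ and $Q$ vanishes at $x_0$ to order at least two. If the order is at least three, then $|\na V|\le C|z-x_0|^{3/2}$ near $x_0$, which contradicts \eqref{eq:hopf}. If it is two, then $F=a(z-x_0)+O(|z-x_0|^2)$. The number $a$ is real, because $V_y=-\im F\le0$ on the axis on both sides of $x_0$. Hence $V$, $V_x$ and $yV_y$ are all $O(y^2)$ at $x_0+iy$, and this again contradicts \eqref{eq:hopf}.
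\end{proof}

\subsection{Limits of remainders}

The two lemmas of this subsection adapt arguments of \cite{FS} to our setting.

\begin{lemma}[Compactness]\label{lem:compact}
Let $v_j$ be the remainders of solutions $u_j$ in a fixed chart. Let $r_j\to0$ and $0<a_j=o(r_j^2)$, and assume that $V_j=v_j(r_j\,\cdot)/a_j$ satisfies $\limsup_j\|V_j\|_\rho<\infty$ for all $\rho>0$. Then a subsequence of $V_j$ converges strongly in $H^1_{\rm loc}(\RR^2)$ to a thin solution. Moreover, for each $\rho$, $|y|=o(r_j)$ uniformly on $\{u_j\circ\vphi=0\}\cap B_{\rho r_j}$.
\end{lemma}

\begin{proof}
Since $V_j\Delta V_j\ge0$, the sequence is bounded in $L^\infty_{\rm loc}\cap H^1_{\rm loc}$. Let $V$ be a weak limit. On $\{u_j\circ\vphi=0\}\cap B_{\rho r_j}$ we have $y^2\le3U=3|v_j|\le C_\rho a_j$, which proves the last statement. By \eqref{eq:v}, $\mathfrak m=-\Delta V$ is then a nonnegative measure supported on the axis, where $V\ge0$. For a test function $\xi\ge0$,
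$$
0\le\langle\mathfrak m,\xi V\rangle=\int\na V\cdot\na(\xi V)\le\liminf_j\int\na V_j\cdot\na(\xi V_j),
$$
while $\int\na V_j\cdot\na(\xi V_j)\le0$ for all $j$. Hence $\langle\mathfrak m,\xi V\rangle=0$ and $\int\xi|\na V_j|^2\to\int\xi|\na V|^2$.
\end{proof}

\begin{lemma}[Blow-ups]\label{lem:blowup}
Assume that $r^{-2}u(r\,\cdot)\to y^2/2$, that $\vphi(0)=0$ and $\vphi'(0)=1$, and that the remainder $v$ has finite order $\lambda$. Every sequence $r_j\to0$ has a subsequence along which $v(r_j\,\cdot)/\|v\|_{r_j}$ converges in $H^1_{\rm loc}$ to a nonzero thin solution, homogeneous of degree $\lambda$, which we call a blow-up of $v$. Moreover, $\lambda\ge3$ and
\begin{equation}\label{eq:lower}
\|v\|_r\ge r^{\lambda+1/4}\qquad\text{for small }r.
\end{equation}
\end{lemma}

\begin{proof}
Integration along rays gives $\|v\|_r-\|v\|_{sr}\le(E(r)|\log s|/\pi)^{1/2}$ for $0<s<1$. By Lemma~\ref{lem:freq}(iii), we can fix $s$ close to $1$ so that $\|v\|_r\le2\|v\|_{sr}$ for all small $r$. Since $\|v\|_r=o(r^2)$, Lemma~\ref{lem:compact} applies. The limit satisfies $\|V\|_1=1$, and it is homogeneous of degree $\lambda$ by Lemma~\ref{lem:freq}(iii) and (T2). In particular $\|v\|_{r/2}/\|v\|_r\to2^{-\lambda}$, which implies \eqref{eq:lower}.

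In view of (T3), it remains to exclude $\lambda=2$. In that case $V=a\re z^2+b\im z^2$, with $a\ge0$. The numbers $\eps_j=r_j^{-2}\|v\|_{r_j}$ tend to zero, and $r_j=o(\eps_j)$ by \eqref{eq:lower}. Since $u-y^2/2=v+O(|z|^3)$,
$$
r_j^{-2}u(r_j\,\cdot)=y^2/2+\eps_jV+o(\eps_j)\qquad\text{in }L^2(\pa B_1).
$$
Letting $\rho\to0$ in (O4) and expanding the square, we get $\langle V,y^2/2-P\rangle_1\ge0$ for all $P\in\mathcal P$. For $P=\frac12(x\cos\alpha+y\sin\alpha)^2$ this reads $a+a\cos2\alpha+b\sin2\alpha\le0$. As $\alpha$ is arbitrary and $a\ge0$, we obtain $a=b=0$, a contradiction.
\end{proof}

\section{Choice of the curve}\label{sect:curve}

Throughout this section $0$ is a singular point and $r^{-2}u(r\,\cdot)\to y^2/2$. We use \emph{graph charts}
$$
\vphi(z)=z+i\psi(z),\qquad \psi(z)=\sum_{j\ge2}c_jz^j,\quad c_j\in\RR,
$$
which map the axis to the graph of $\psi$. A graph chart is $R$-admissible for all small $R$. An odd part in a blow-up indicates that the curve can be improved, and our goal is to remove it.

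\begin{proposition}\label{prop:alternative}
One of the following holds.
\begin{itemize}
\item[(a)] In some polynomial graph chart, the remainder has finite order and all its blow-ups are even.
\item[(b)] In some graph chart, the remainder vanishes near the origin.
\end{itemize}
\end{proposition}

In the rest of the section, $C$ denotes absolute constants. It is essential that they do not depend on the integer $k$.

\subsection{The odd coefficient}

\begin{lemma}\label{lem:odd}
Let $\vphi$ be an $R$-admissible graph chart and $k\ge3$ an integer. Assume that $v$ has order at least $k$ and that $\|v\|_R\le\eps$. Then $b(r)=r^{-k}\langle v,\sin k\theta\rangle_r$ has a limit $b_k(v)$ as $r\to0$, and $|b_k(v)|\le\eps R^{-k}$. If $0<\delta\le1/k$ and $r\le(1-\delta)R$, then
\begin{equation}\label{eq:odd}
R^k|b(r)-b_k(v)|\le C\eps\Big(\frac rR\Big)^{1/2}\Big(\frac1k+\frac{\eps^{1/2}}{\delta^{5/4}R}\Big).
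\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:freq}(ii), $\|v\|_r\le\eps(r/R)^k$, so $|b(r)|\le\eps R^{-k}$. Green's formula gives
\begin{equation}\label{eq:green}
\pi r^{2k+1}b'(r)=\beta\int_{B_r}\omega v\im z^k-\int_{K\cap B_r}\omega\im z^k .
\end{equation}
The first term on the right is at most $C\eps R^{-k}r^{2k+2}/k$ in absolute value.

For the second term, let $r'=r/(1-\delta)\le R$. Since $\delta\le1/k$, we have $\|v\|_{r'}\le4\eps(r/R)^k$. As $v^2$ is subharmonic, $|v|\le C\delta^{-1/2}\|v\|_{r'}$ in $B_r$. The mean $\bar v(s)$ of $v$ on $\pa B_s$ satisfies
$$
2\pi s\,\bar v'(s)=\beta\int_{B_s}\omega v-\int_{K\cap B_s}\omega .
$$
Integrating this against $ds/s$ over $(r,r')$, we find $\int_{K\cap B_r}\omega\le C\delta^{-1}\|v\|_{r'}$. On $K\cap B_r$ we have $y^2\le3|v|$ and $|\im z^k|\le kr^{k-1}|y|$. Altogether,
$$
\int_{K\cap B_r}\omega|\im z^k|\le Ck\,\delta^{-5/4}\eps^{3/2}r^{k-1}(r/R)^{3k/2}.
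$$
Thus \eqref{eq:green} yields
$$
|b'(r)|\le C\eps R^{-k}r/k+Ck\,\delta^{-5/4}\eps^{3/2}R^{-3k/2}r^{k/2-2}.
$$
We integrate from $0$ to $r$, using $k/2-1\ge k/6\ge1/2$.
\end{proof}

\subsection{Moving the curve}

\begin{lemma}\label{lem:move}
Let $k\ge3$ and $c\in\RR$. Let $\vphi$ and $\hat\vphi=\vphi+icz^{k-1}$ be $R$-admissible graph charts, with remainders $v$ and $\hat v$. On the disc where $|z|+2|c||z|^{k-1}<R$ and $k|c||z|^{k-2}<1$, the map $\tau=\vphi^{-1}\circ\hat\vphi$ is defined, $|\tau(z)-z|\le2|c||z|^{k-1}$, and
\begin{equation}\label{eq:move}
\hat v=v\circ\tau+\frac ck\big(\im z^k+\mathcal E\big),\qquad |\mathcal E(z)|\le C|z|^k\Big(\frac{|z|^2}k+k|c||z|^{k-2}\Big).
\end{equation}
In particular, $\hat v=v+\frac ck\im z^k+o(|z|^k)$ as $z\to0$.
\end{lemma}

\begin{proof}
For $0\le s\le1$, the chart $\vphi_s=\vphi+iscz^{k-1}$ is $R$-admissible. Let $U_s$ and $L_s$ be given by Lemma~\ref{lem:model}, and let $\mathcal U_s=U_s\circ\vphi_s^{-1}$. This function solves $\Delta\mathcal U_s=1+\beta\mathcal U_s$ and vanishes with its gradient on the curve $\vphi_s((-R,R))$. On that curve $D^2\mathcal U_s=\nu\otimes\nu$, where $\nu$ is the upward unit normal, whose vertical component is $1/|\vphi_s'|$. Differentiating the identities $\mathcal U_s(\vphi_s(x))=0$ and $\na\mathcal U_s(\vphi_s(x))=0$ in $s$, we get
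$$
\pa_s\mathcal U_s=0,\qquad \pa_\nu\pa_s\mathcal U_s=-cx^{k-1}/|\vphi_s'(x)|\qquad\text{at }\vphi_s(x).
$$
So $(\pa_s\mathcal U_s)\circ\vphi_s$ has Cauchy data $(0,-cx^{k-1})$ on the axis. It solves the same equation as $L_s$, and hence equals $-\frac ckL_s$.

Since $|\vphi_s'-1|\le1/2$, the contraction principle shows that $\tau_s=\vphi_s^{-1}\circ\hat\vphi$ is defined on the disc in the statement, with $|\tau_s(z)-z|\le2|c||z|^{k-1}$. Therefore
$$
\hat v(z)-v(\tau(z))=(\mathcal U_0-\mathcal U_1)(\hat\vphi(z))=\frac ck\int_0^1L_s(\tau_s(z))\,ds.
$$
We have $|\tau_s(z)|\le(1+2/k)|z|$, and so $|\tau_s(z)^k-z^k|\le Ck|c||z|^{2k-2}$. Together with \eqref{eq:L}, this proves \eqref{eq:move}. The last assertion follows because $\na v=o(|z|)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:alternative}}

\emph{Step 1. The iteration.} We start from $\vphi_3(z)=z$, whose remainder $v_3$ has order at least $3$ by Lemma~\ref{lem:blowup}. Given a polynomial graph chart $\vphi_k$ whose remainder $v_k$ has order at least $k$, we set
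$$
b_k=b_k(v_k),\qquad \vphi_{k+1}=\vphi_k-ikb_kz^{k-1}.
$$
By Lemmas~\ref{lem:freq}(ii) and \ref{lem:move}, the new remainder $v_{k+1}$ has order $\lambda\ge k$, and $b_k(v_{k+1})=0$.

The odd part of a blow-up is a homogeneous harmonic polynomial. If $k<\lambda<k+1$, it vanishes and (a) holds. If $\lambda=k$, it is a multiple of $\im z^k$. In that case \eqref{eq:odd} gives $\langle v_{k+1},\sin k\theta\rangle_r=O(r^{k+1/2})$, which is $o(\|v_{k+1}\|_r)$ by \eqref{eq:lower}, so (a) holds again. Otherwise $\lambda\ge k+1$, and we continue. It remains to prove (b) when the iteration never stops.

\emph{Step 2. The quantitative claim.} Let $k_0$ be a large absolute constant, and define
$$
\delta_k=k^{-3/2},\qquad R_{k_0}=1,\qquad R_{k+1}=(1-\delta_k)^2R_k .
$$
For $k_0$ large, all the radii $R_k$ exceed $1/2$. The iteration commutes with the rescaling that replaces $u$, $\vphi_k$ and $v_k$ by $\rho^{-2}u(\rho\,\cdot)$, $\rho^{-1}\vphi_k(\rho\,\cdot)$ and $\rho^{-2}v_k(\rho\,\cdot)$. Taking $\rho$ small, we may assume that the inequalities
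\begin{equation}\label{eq:induction}
\|v_k\|_{R_k}\le k^{-10},\qquad [\vphi_k'-1]_{R_k}\le\frac\eta2+4\sum_{k_0\le j<k}j^{-7}
\end{equation}
hold for $k=k_0$. We prove them for all $k\ge k_0$ by induction. For $k_0$ large, the right-hand side of the second one is always below $\eta$.

\emph{Step 3. The induction.} Assume \eqref{eq:induction}, and write $R=R_k$, $\delta=\delta_k$, $\eps=k^{-10}$ and $c=-kb_k$. By Lemma~\ref{lem:odd}, $|b_k|\le\eps R^{-k}$. Hence
\begin{equation}\label{eq:increment}
[\vphi_{k+1}'-\vphi_k']_R\le k^2|c|R^{k-2}\le4k^{-7}.
\end{equation}
This gives the second inequality for $k+1$, and shows that $\vphi_{k+1}$ is $R$-admissible. We also have $|c|R^{k-2}\le4k^{-9}$, so Lemma~\ref{lem:move} applies for $|z|\le R':=(1-\delta)R$. It gives
\begin{equation}\label{eq:step}
v_{k+1}+b_k\im z^k=v_k\circ\tau+O(\eps/k),\qquad |\tau(z)|\le(1+\delta)|z|,
\end{equation}
with an absolute implied constant.

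The map $\tau$ is holomorphic and fixes the origin, and $v_k^2$ is subharmonic. Bounding $v_k^2$ by its least harmonic majorant in $B_{(1+\delta)r}$ (Littlewood's subordination principle), and then using Lemma~\ref{lem:freq}(ii), we get
\begin{equation}\label{eq:subordination}
\|v_k\circ\tau\|_r\le\|v_k\|_{(1+\delta)r}\le\eps\big((1+\delta)r/R\big)^k\qquad\text{for }r\le R'.
\end{equation}
In particular, \eqref{eq:step} yields the crude bound $\|v_{k+1}\|_{R'}\le3\eps$.

To improve it, we use that $v_{k+1}$ is almost orthogonal to the term that was removed. Let $r=R_{k+1}=(1-\delta)R'$. We apply \eqref{eq:odd} to $v_{k+1}$ in $B_{R'}$, recalling that $b_k(v_{k+1})=0$:
$$
|\langle v_{k+1},\sin k\theta\rangle_r|\le C\eps\big(k^{-1}+k^{15/8-5}\big)\le C\eps/k.
$$
By \eqref{eq:step}, the component of $v_{k+1}$ orthogonal to $\sin k\theta$ on $\pa B_r$ has norm at most $\|v_k\circ\tau\|_r+C\eps/k$. Since $(1+\delta)r\le(1-\delta)R$, we conclude from \eqref{eq:subordination} that
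$$
\|v_{k+1}\|_{R_{k+1}}\le\eps\Big((1-\delta)^k+\frac Ck\Big)\le k^{-10}\Big(1-\frac1{2\sqrt k}+\frac Ck\Big)\le(k+1)^{-10},
$$
provided $k_0$ is large. This closes the induction.

\emph{Step 4. The limit.} By \eqref{eq:increment}, $\vphi_k'$ converges in $\mathcal A_{1/2}$, and the limit defines a $\frac12$-admissible graph chart $\vphi$. By Lemma~\ref{lem:model}, $v_k$ converges uniformly in $B_{1/2}$ to the remainder $v$ in this chart. Since $\|v_k\|_r\le k^{-10}$ for all $r\le1/2$, we have $v=0$ in $B_{1/2}$. \qed

\section{One-sided perturbations}\label{sect:one.sided}

We now prove Theorem~\ref{thm:local}, with $X_0=0$. We say that a solution $\tilde u$ is \emph{ordered} with $u$ if $\tilde u-u$ does not change sign. It is \emph{strictly ordered} if, in addition, $\tilde u\ne u$ at every point of $\{u>0\}$.

\begin{lemma}\label{lem:common}
If $\tilde u$ is strictly ordered with $u$, then no point is singular for both.
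\end{lemma}

\begin{proof}
Suppose that the origin is such a point. The two quadratic forms given by (O2) are ordered and have the same trace, so they coincide. After a rotation, both solutions are therefore positive in the sector $\{0<r\le r_0,\ |\theta|\le3\pi/8\}$, for some $r_0>0$. There, $d=|\tilde u-u|$ is positive and solves $\Delta d=\beta d$. The function $\zeta=r^{3/2}\cos(4\theta/3)$ vanishes on the sides of the sector, and $\Delta\zeta=\frac{17}{36}r^{-2}\zeta\ge\beta\zeta$ if $r_0$ is small. By the maximum principle $d\ge c\,\zeta$ for some $c>0$. This is impossible, because $d=O(r^2)$.
\end{proof}

\subsection{Points of finite order}

\begin{proposition}\label{prop:finite}
Assume that case {\rm(a)} of Proposition~\ref{prop:alternative} holds. Let $u_j\to u$ uniformly be solutions ordered with $u$, possibly equal to $u$. Then there is no sequence $X_j\to0$ such that $X_j\ne0$ is a singular point of $u_j$.
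\end{proposition}

\begin{proof}
Suppose that there is one. We may assume that all the differences $u_j-u$ have the same sign. Let $\vphi$ be the chart given by (a), let $v$ and $v_j$ be the remainders of $u$ and $u_j$, and let $\lambda$ be the order of $v$. We fix $R$ so small that $\vphi(a+\cdot)$ is $R$-admissible for all $|a|\le R$. We write $z_j=x_j+iy_j=\vphi^{-1}(X_j)$.

\emph{Step 1. The scale of the perturbation.} Let $r_j$ be the least $r\in[|z_j|,R]$ such that
$$
\|v_j-v\|_s\le\|v\|_s\qquad\text{for all }s\in[r,R].
$$
As $\|v\|_s>0$ for $s>0$, this is well defined for large $j$, and $0<r_j\to0$. Moreover,
\begin{equation}\label{eq:either}
\text{either }r_j=|z_j|\quad\text{or}\quad\|v_j-v\|_{r_j}=\|v\|_{r_j}.
\end{equation}
Let $a_j=\|v\|_{r_j}$. Along a subsequence, $v(r_j\,\cdot)/a_j$ converges to an even blow-up $h$. By the choice of $r_j$ and Lemma~\ref{lem:compact}, we may also assume that $V_j=v_j(r_j\,\cdot)/a_j$ converges in $H^1_{\rm loc}$ to a thin solution $V$, with $\|V\|_\rho\le2\rho^\lambda$ for $\rho\ge1$. The same lemma gives $y_j=o(r_j)$, so we may assume that $z_j/r_j\to x_0\in[-1,1]$.

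The function $V-h$ does not change sign, and neither does its even part $V_e-h$. If $V_e=h$, then $V-h$ is odd and of one sign, hence zero. So \eqref{eq:either} implies that
\begin{equation}\label{eq:either2}
\text{either }|x_0|=1\quad\text{or}\quad V_e\ne h.
\end{equation}

\emph{Step 2. The limit is degenerate at $x_0$.} Let $\frac12y^2\Theta^a$ be the model solution for the chart $\vphi(a+\cdot)$, and let $\Theta=\Theta^0$, so that $\Theta(0)=1$. By Lemma~\ref{lem:model}, $\Theta^a$ is Lipschitz in $a$. For real $a$, uniqueness for the Cauchy problem gives $\Theta^a=\Theta(a+\cdot)$. Hence $\Theta^{z_j}(z)=\Theta(z_j+z)+O(|y_j|)$ for $|z|\le r_j$. The remainder of $u_j$ in the chart $\vphi(z_j+\cdot)$ is
$$
\tilde v_j(z)=v_j(z_j+z)+\tfrac12(y+y_j)^2\,\Theta(z_j+z)-\tfrac12y^2\,\Theta^{z_j}(z).
$$
With $\sigma_j=y_jr_j/a_j$, and since $y_j=o(r_j)$, we obtain
$$
\tilde v_j(r_jz)/a_j=V_j(z_j/r_j+z)+\sigma_j\big(y+o(1)\big),
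$$
where $o(1)\to0$ uniformly for $|z|\le1$.

Since $X_j$ is singular for $u_j$, Lemma~\ref{lem:freq}(i) gives $\|\tilde v_j\|_{\rho r_j}\le2\rho^2\|\tilde v_j\|_{r_j}$ for $0<\rho<1$. If $|\sigma_j|\to\infty$ along a subsequence, we divide by $a_j|\sigma_j|$ and get $\|y\|_\rho\le2\rho^2\|y\|_1$, which is false for small $\rho$. So we may assume that $\sigma_j\to\sigma\in\RR$, and then
$$
\|V(x_0+\cdot)+\sigma y\|_\rho\le C\rho^2\qquad\text{for }0<\rho<1.
$$
Taking even parts, we see that $V_e$ satisfies \eqref{eq:degenerate}. By Proposition~\ref{prop:ordered}, $V_e=h$ and $x_0=0$. This contradicts \eqref{eq:either2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

If (i) fails, there are solutions $u_j\to u$, strictly ordered with $u$, which have singular points $X_j\to0$. By Lemma~\ref{lem:common}, $X_j$ is not singular for $u$; in particular $X_j\ne0$. Let $P\in\mathcal P$ be the limit of $r^{-2}u(r\,\cdot)$. Either $P$ is positive definite, or $P=y^2/2$ after a rotation and Proposition~\ref{prop:alternative} applies. In each of the three resulting cases we prove (ii) and rule out the sequence $X_j$.

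\emph{Case 1: $P$ is positive definite.} The origin is an isolated zero of $u$, so (ii) holds. Given $\delta>0$, (O4) provides $r>0$ such that
$$
\|\rho^{-2}u_j(X_j+\rho\,\cdot)-P\|_1\le\delta\qquad\text{for all $\rho\le r$ and all large }j.
$$
These functions are uniformly Lipschitz on $\pa B_1$, by (O1). If $\delta$ is small, it follows that $X_j$ is the only zero of $u_j$ in $B_r(X_j)$. Thus, for large $j$, we have $u_j(0)>0=u(0)$ and $u_j(X_j)=0<u(X_j)$. This contradicts the ordering.

\emph{Case 2: alternative {\rm(a)} holds.} Proposition~\ref{prop:finite} rules out the sequence $X_j$. Applied with $u_j=u$, it also shows that $0$ is an isolated singular point.

\emph{Case 3: alternative {\rm(b)} holds.} Then $u\circ\vphi=U$ in some disc $B_r$. The zero set of $u$ in $\vphi(B_r)$ is the analytic arc $\gamma=\vphi((-r,r))$, so (ii) holds. All points of $\gamma$ are singular for $u$, hence $X_j\notin\gamma$. Consequently $u(X_j)>0=u_j(X_j)$, and the ordering is $u_j\le u$.

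Along a subsequence, all the points $X_j$ lie in the same component $D$ of $\vphi(B_r)\setminus\gamma$. Since $u_j$ and $\na u_j$ vanish on $\gamma$, the function $u_j\chi_D$ solves \eqref{eq:obstacle} in $\vphi(B_r)$, and $X_j$ is a singular point for it. But $u_j\chi_D\to u\chi_D$, for which the origin is regular. This contradicts (O3). \qed

\section{The singular times}\label{sect:times}

We return to the evolution problems. Theorem~\ref{thm:local} handles compact time intervals, so we first treat large and small times.

\subsection{Large times}

The next lemma is the reflection argument of \cite[Section 6]{MPQ}, applied to $u$. Let $\mathcal S$ denote $\supp n^0$ for problem \eqref{eq:global} and $\overline O$ for problem \eqref{eq:HS}, and fix $R$ with $\mathcal S\subset B_R$.

\begin{lemma}\label{lem:large}
For both problems there is $t_2$ such that, for all $t\ge t_2$, $u(t)$ is positive on $\overline{B_R}$ and has no singular points.
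\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Dirichlet Green operator of $\beta-\Delta$ in $B_{2R}$, with $\beta=0$ for \eqref{eq:HS}. For \eqref{eq:global}, the maximum principle gives $u(t)\ge\ee^{gt}\mathcal Gn^0-\mathcal G1$. For \eqref{eq:HS} it gives $u(t)\ge tq-\mathcal G1$, where $q$ is the capacitary potential of $\overline O$ in $B_{2R}$. In both cases $u(t)>0$ on $\overline{B_R}$ for large $t$.

Let $|X_0|>R$ and $u(X_0,t)=0$. Take $X$ in the open cone
$$
\{X:\ (X-X_0)\cdot(X_0-Y)>0\text{ for all }Y\in\overline{B_R}\},
$$
and let $\Pi$ be the reflection that exchanges $X$ and $X_0$. The half-plane bounded by the mirror line and containing $X$ does not meet $B_R$. In it, $u(t)$ solves \eqref{eq:obstacle}, and $u(t)\circ\Pi$ is a supersolution with the same boundary values. Hence $u(X,t)\le u(X_0,t)=0$. So $u(t)$ vanishes in an open cone with vertex $X_0$, and $X_0$ cannot be singular, by (O2).
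\end{proof}

\subsection{Small times}

\begin{lemma}\label{lem:small}
Let $n^0=\chi_{\Omega_0}$, with $\Omega_0$ a bounded open set of class $C^2$. Then $t_*=0$, and all small times $t>0$ are nonsingular.
\end{lemma}

\begin{proof}
Fix $\rho>0$, with $\beta\rho^2\le1$, such that $\Omega_0$ satisfies the interior and exterior ball conditions with radius $\rho$. We compare $u(t)$ with two $C^{1,1}$ functions of $r=|X-a|$.

Let $B_\rho(a)\subset\Omega_0$ and $\rho_t=\rho(1+gt/4)^{1/2}$. There is a radial function $\underline u$, positive exactly for $r<\rho_t$, with $\Delta\underline u=-gt/2$ for $r<\rho$ and $\Delta\underline u=2$ for $\rho<r<\rho_t$. Since $\underline u\le gt\rho^2/8+O(t^2)$, it is a subsolution of \eqref{eq:global} for small $t$. Hence $\Omega(t)$ contains the $ct$-neighborhood of $\Omega_0$, for some $c>0$. In particular $t_*=0$.

Now let $B_\rho(a)$ be disjoint from $\Omega_0$, with $a$ within distance $\rho$ of $\Omega(1)$. Fix $D$ such that $\overline{\Omega(1)}\subset B_D(a)$ for all such $a$. Define $\overline u$ by
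$$
\overline u=0\ \text{ for }r\le\rho-At,\qquad \Delta\overline u=1\ \text{ for }\rho-At<r<\rho,\qquad \Delta\overline u=1-\ee^{gt}\ \text{ for }\rho<r<D.
$$
If $A$ is large and $t$ is small, then $\overline u$ is nondecreasing in $r$, and so it is a nonnegative supersolution of \eqref{eq:global}. It follows that $u(t)\le Ct(t+(r-\rho)_+)$, and that $\Omega(t)$ lies in the $At$-neighborhood of $\Omega_0$.

Suppose that $X_j$ is a singular point at time $t_j\to0$. Choose coordinates centered at the point of $\pa\Omega_0$ nearest to $X_j$, with outer normal $i$, and let $u_j(z)=t_j^{-2}u(t_jz,t_j)$. A subsequence converges in $C^1_{\rm loc}$ to a function $u_\infty$ such that
$$
0\le u_\infty\le C(1+|y|),\qquad \{u_\infty>0\}\subset\{y<A\},\qquad \Delta u_\infty=\chi_{\{u_\infty>0\}\cap\{y>0\}}.
$$
By interior estimates, $\na u_\infty$ is bounded. The derivative $\pa_xu_\infty$ is harmonic in $\{u_\infty>0\}$ and vanishes elsewhere. So $|\pa_xu_\infty|$ is a bounded subharmonic function in the plane, hence constant, hence zero. Thus $u_\infty$ depends only on $y$, and in $\{y>0\}$ it equals $\frac12(y_0-y)_+^2$ for some $y_0\ge0$. It has no singular points there. However, the singular points of $u_j$ that correspond to $X_j$ lie on the segment $i[c,A]$. This contradicts (O3).
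\end{proof}

\subsection{Proof of Theorems \ref{thm:tumor} and \ref{thm:HS}}

Let $0<s<t$. For the tumor, \eqref{eq:baiocchi} gives $u(t)\ge\ee^{g(t-s)}u(s)$, and $u$ is locally Lipschitz in time because $0\le p\le g/\beta$. For \eqref{eq:HS}, the comparison principle gives $\frac tsu(s)\le u(t)\le u(s)+t-s$. In both cases $t\mapsto u(t)$ is continuous in the uniform norm, and the solutions at two different times are strictly ordered.

By Lemma~\ref{lem:large}, $t_*<\infty$. Fix $t_1>t_*$ for the tumor, or $t_1>0$ for \eqref{eq:HS}. The singular times $t\ge t_1$ lie in $[t_1,t_2]$. The corresponding singular points lie in the compact set $\supp u(t_2)\setminus\{u(t_1)>0\}$, which is disjoint from $\mathcal S$. If there were infinitely many such times, we could find singular points $X_j\to X_0$ at times $s_j\to s_0$, with $s_j\ne s_0$. By (O3), $X_0$ would be singular for $u(s_0)$, and this contradicts Theorem~\ref{thm:local}(i). We have proved Theorem~\ref{thm:HS} and part (i) of Theorem~\ref{thm:tumor}. Part (ii) follows from (i) and Lemma~\ref{lem:small}.

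For (iii), fix $t>t_*$. The singular set of $u(t)$ is compact. By Theorem~\ref{thm:local}(ii), its non-isolated points form a relatively open subset which is an analytic one-dimensional manifold. This subset is also closed, so it is a finite union of Jordan curves, and the remaining singular points are finite in number. If $t$ is not singular, then $\pa\Omega(t)$ is itself a compact analytic one-dimensional manifold, and its continuity in time follows from (O3). \qed

\end{document}
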